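\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\length}{length}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\F{\mathcal{F}}
\def\E{\mathcal{E}}
\def\bK{\bar K}
\def\bKF{\bar K_{\F}}
\def\bL{\bar L}

\begin{document}
\title[The BMY inequality up to Frobenius]{The Bogomolov--Miyaoka--Yau inequality up to Frobenius in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an irregular surface over an algebraically closed field $k$ of characteristic $p$, where $p$ is large in terms of the Euler number $c_2(X)$ alone. We prove that there is a purely inseparable rational map $X\dashrightarrow Y$ such that either $Y$ is not of general type, or $Y$ is minimal of general type and
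\begin{itemize}
\item[a)] $c_1^2(Y)\le 3c_2(X)$,
\item[b)] $Y$ lifts to the Witt vectors $W(k)$.
\end{itemize}
The same holds for every surface with a nonconstant map to a variety with nef cotangent bundle. We also prove a gap theorem: an irregular minimal surface of general type satisfies either $c_1^2\le 3c_2$ or $c_1^2\ge \epsilon p$, where $\epsilon>0$ depends only on $c_2$. The order $p$ is optimal. Neither result assumes liftability or ordinarity.
\end{abstract}

\maketitle

\section{Introduction}\label{s0}

The Bogomolov--Miyaoka--Yau (BMY) inequality $c_1^2\le 3c_2$ bounds the volume of a minimal complex surface of general type by its Euler number. In characteristic $p>0$ there is no such bound. Szpiro \cite{Sz79} pulled back a smooth nonisotrivial fibration by powers of Frobenius, which fixes $c_2$ and sends $c_1^2$ to infinity. Urz\'ua \cite{Ur17} proved that Chern slopes are dense in $[2,\infty)$ among surfaces with the \'etale fundamental group of any given curve, and also among simply connected surfaces with reduced Picard scheme. The latter greatly strengthens Jang's counterexample \cite{Ja10} to a conjecture of Parshin.

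Let us recall what is known in the positive direction. Langer \cite{La15} proved the BMY inequality for surfaces which lift to $W_2(k)$, when $p\ge3$. Weaker inequalities hold under Hodge--Witt hypotheses \cite{Jo14,SX26}. For semistable fibrations, Szpiro \cite{Sz81} bounded $c_1^2$ in terms of the genera and the number of singular fibers, once all Frobenius base changes have been undone.

The constructions in \cite{Sz79} and \cite{Ur17} both start from a Frobenius base change, and a purely inseparable map is invisible to the \'etale topology. So we ask: \textit{does the BMY inequality hold up to purely inseparable maps?} Our main theorem answers this for irregular surfaces, when $p$ is large compared with the Euler number. Surfaces are nonsingular and projective unless we say otherwise, and \emph{irregular} means $b_1>0$. An \emph{inseparable quotient} of $X$ is a surface $Y$ with a dominant purely inseparable rational map $X\dashrightarrow Y$, possibly birational.

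\begin{theorem}\label{main}
For every integer $e$ there is $p_0(e)$ with the following property. Let $X$ be a surface over an algebraically closed field $k$ of characteristic $p>p_0(e)$, with $c_2(X)\le e$. Assume that $X$ is irregular or, more generally, that it has a nonconstant morphism to a nonsingular projective variety with nef cotangent bundle. Then either some inseparable quotient of $X$ is not of general type, or $X$ has an inseparable quotient $Y$, minimal and of general type, such that
\begin{itemize}
\item[a)] $c_1^2(Y)\le 3c_2(X)$,
\item[b)] $Y$ has a projective lifting to $W(k)$.
\end{itemize}
\end{theorem}

The point is that $p_0$ does not depend on $c_1^2(X)$, nor on any polarization. The surfaces $X$ in the theorem form an unbounded class, even for fixed $p$, and they need not carry a fibration of bounded genus.

In the second case of the theorem, $X$ is dominated by a surface which lifts to characteristic zero. Moreover, by Grothendieck's specialization theorem, the prime-to-$p$ quotient of $\pi_1^{\text{\'et}}(X)$ is that of a minimal complex surface of general type with $c_1^2\le 3c_2(X)$. In contrast, van Dobben de Bruyn \cite{vD21} found, for every $p$, ample surfaces in the cube of a curve $C$ of genus at least two which are not dominated by any liftable smooth proper variety. Their inseparable quotients dominate a Frobenius twist of $C\times C$, and so are of general type. Thus $p_0$ has to depend on $e$.

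One may also ask when the inequality holds for $X$ itself. Boundedness gives it when $p$ is very large in terms of $c_1^2$, but gives no useful rate. Our second result says that for fixed $c_2$ the rate is linear.

\begin{theorem}\label{main2}
For every integer $e$ there is $\epsilon(e)>0$ with the following property. Let $X$ be a minimal surface of general type in characteristic $p>0$ with $c_2(X)\le e$, which is irregular or has nef cotangent bundle. If $c_1^2(X)<\epsilon(e)\,p$, then
\begin{itemize}
\item[a)] $c_1^2(X)\le 3c_2(X)$,
\item[b)] $X$ has a projective lifting to $W(k)$.
\end{itemize}
\end{theorem}

The order $p$ is optimal. Reduce a Kodaira fibration over $\overline{\mathbb Q}$ modulo $p$, and pull it back once by the Frobenius of the base. The result is irregular, has the same $c_2$, and has $c_1^2=2c_2+p\,\omega^2$, where $\omega$ is the relative canonical class of the original fibration. We do not compute $p_0(e)$ or $\epsilon(e)$. We also do not know whether the hypothesis on maps can be dropped; see Remark \ref{limits}.

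Our starting point is Shepherd-Barron's idea \cite{SB91} of studying surfaces with $c_1^2>4c_2$ through the foliation which destabilizes the cotangent bundle. We would like to divide by this foliation repeatedly. There are two difficulties. The quotients have uncontrolled singularities, so we work with log Chern numbers, treating the negative part of the Zariski decomposition in the spirit of Miyaoka \cite{Mi84}. More seriously, when $p$ is large the foliation has no numerical reason to be $p$-closed, and a quotient could have larger volume. The key is Proposition \ref{nonbig}: if the foliation is not tangent to the fibers of the given map, then its canonical class is not big. This makes all estimates independent of $p$. (Over $\C$, small volumes of foliations with effective canonical class are studied in \cite{GHL26}.) For Theorem \ref{main2} we also use the descending chain condition for volumes, due to Alexeev, in the form proved by Hacon and Kov\'acs \cite{HK19}.

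In \S\ref{s1} we introduce the log surfaces we need. In \S\ref{s2} we review foliations and their quotients. In \S\ref{s3} we construct the foliation and prove that its canonical class is not big, using a numerical lemma from the appendix. In \S\ref{s4} we prove Theorem \ref{main}, and in \S\ref{s5} we prove Theorem \ref{main2}.

\section{Rational forests and their log Chern numbers}\label{s1}

In this section $k$ is algebraically closed of any characteristic. The volume $\vol(D)$ of a pseudoeffective divisor is the self-intersection of the positive part of its Zariski decomposition; other divisors have volume $0$. Volumes do not decrease under birational pushforward, and a finite pullback multiplies them by the degree. If $P$ is nef and big, the Hodge index theorem gives
\begin{equation}\label{hodge}
\vol(D)\le \max(P\cdot D,0)^2/P^2 .
\end{equation}

\begin{definition}
An \emph{admissible pair} $(Y,E)$ is a surface $Y$ with a simple normal crossings divisor $E$, possibly zero, whose connected components are trees of $\P^1$'s. If $E$ has $r$ irreducible components, we put
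$$\bK=K_Y+E,\qquad e(Y,E)=c_2(Y)-r,\qquad V(Y,E)=\vol(\bK).$$
\end{definition}

Let $t$ be the number of connected components of $E$. The log Chern number $\bar c_2=c_2(\Omega^1_Y(\log E))$ is the $\ell$-adic Euler characteristic of $Y\setminus E$, and
\begin{equation}\label{logchern}
\bar c_2=e(Y,E)-t,\qquad \bK\cdot E=-2t .
\end{equation}
If we blow up a point and add the exceptional curve to $E$, we get an admissible pair with the same $e$ and $V$.

We recall the structure of a dlt surface pair $(Z,B_Z)$ with $B_Z$ reduced \cite[\S3.3]{Ko13}. The components of $B_Z$ are nonsingular, and they meet transversally at nonsingular points of $Z$. Over a singular point on $B_Z$, the minimal resolution has a chain of $\P^1$'s, met once and transversally by the strict transform of $B_Z$, at an end component. We call this chain a \emph{twig}. Over any other singular point it has a tree of $\P^1$'s with at most three ends.

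\begin{proposition}\label{minimal}
Let $(Y_0,E_0)$ be admissible, with $Y_0$ of general type. There is an admissible pair $(Y,E)$, with $Y$ birational to $Y_0$ and with $e$ and $V$ no larger, such that:
\begin{itemize}
\item[1.] No admissible pair on a surface birational to $Y$ has smaller Picard number and no larger $e$ and $V$.
\item[2.] $Y$ is the minimal resolution $g\colon Y\to Z$ of a dlt pair $(Z,B_Z)$ with $K_Z+B_Z$ nef, and $E=B+G$, where $B$ is the strict transform of $B_Z$ and $G$ is the reduced exceptional divisor.
\end{itemize}
\end{proposition}

\begin{proof}
Among the admissible pairs birational to $Y_0$ with no larger $e$ and $V$, take $(Y,E')$ of least Picard number. The $(K_Y+E')$-minimal model program \cite{Ta14} gives $g\colon Y\to Z$ with $(Z,B_Z=g_*E')$ dlt and $K_Z+B_Z$ nef. Discrepancies increase strictly over the points where $g$ is not an isomorphism, so $g$ is an isomorphism over the nodes of $B_Z$. Hence $B_Z$ is a union of trees of $\P^1$'s.

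On the minimal resolution of $Z$, the divisor $E=B+G$ therefore defines an admissible pair, with volume $V(Y,E')$. Its $e$ is $e(Y,E')$ minus the number of $g$-exceptional curves not contained in $E'$. Since $Y$ dominates this resolution and has least Picard number, it is equal to it.
\end{proof}

We call such a pair \emph{minimal}. For instance $(X,0)$ is minimal if $X$ is a minimal surface of general type. For a minimal pair we always use the following notation. The morphism to the minimal model is $\sigma\colon Y\to S$, and
$$H=\sigma^*K_S,\qquad T=H^2,\qquad P=g^*(K_Z+B_Z),\qquad V=P^2=V(Y,E).$$
We have $\bK=P+N$ with $0\le N\le G$, and $K_Y\cdot\Gamma\ge0$ for each curve $\Gamma\subset G$. Write
$$P=K_Y+\Delta,\qquad \Delta=E-N=\sum c_\Gamma\Gamma .$$
If $\Gamma\subset G$ and $\Gamma^2=-m$, then $0=P\cdot\Gamma\ge m-2-c_\Gamma m$. So
\begin{equation}\label{third}
c_\Gamma\ge 1/3\quad\text{for all }\Gamma\subset E\text{ with }\Gamma^2\le-3 .
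\end{equation}
This applies when $H\cdot\Gamma>0$, since then $K_Y\cdot\Gamma>0$. Therefore
\begin{equation}\label{degE}
T\le V,\qquad H\cdot E\le 3H\cdot \Delta\le 3H\cdot P\le 3V .
\end{equation}

\section{Review of foliations and inseparable quotients}\label{s2}

From now on $k$ has characteristic $p>2$. We refer to \cite{RS76,Ek88} for the basic facts. A \emph{foliation} on a surface $Y$ is a saturated invertible subsheaf $\F=\O_Y(-K_\F)$ of $T_Y$. It induces a foliation on every birational model. A curve $C$ which is not invariant satisfies $(K_\F+C)\cdot C\ge0$. On the blowup of a point $y$, with exceptional curve $C$, the canonical class of the foliation is the pullback of $K_\F$ minus $(l-1)C$. Here $l\ge0$, and $l=0$ exactly when $\F$ is regular at $y$.

Let $(Y,E)$ be admissible. Let $\bKF$ be the sum of $K_\F$ and the noninvariant components of $E$, and let $\bL=\bK-\bKF$. There is an exact sequence
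$$0\to\O_Y(\bL)\to\Omega^1_Y(\log E)\to \mathcal I_\Sigma\otimes\O_Y(\bKF)\to0$$
with $\Sigma$ finite, and every saturated invertible subsheaf of $\Omega^1_Y(\log E)$ arises in this way. Thus
\begin{equation}\label{c2}
\bL\cdot\bKF+\length\Sigma=\bar c_2 .
\end{equation}
Logarithmic vector fields are stable under $p$-th powers. So if $\F$ is not $p$-closed, then $p\bKF-\bL$ is linearly equivalent to an effective divisor.

If $\F$ is $p$-closed, the quotient $\pi\colon Y\to Y/\F$ is a purely inseparable morphism of degree $p$ onto a normal surface, and $\pi^*K_{Y/\F}=K_Y+(p-1)K_\F$. The pullback of $\pi(C)$ is $C$ if $C$ is invariant, and $pC$ otherwise. Hence
\begin{equation}\label{canonical}
\pi^*\big(K_{Y/\F}+\pi(E)\big)=\bK+(p-1)\bKF .
\end{equation}

\begin{lemma}\label{quotient}
If $\F$ is $p$-closed, there is an admissible pair $(Y',E')$, with $Y'$ birational to $Y/\F$, such that
$$e(Y',E')=e(Y,E),\qquad V(Y',E')\le\tfrac1p\vol\big(\bK+(p-1)\bKF\big).$$
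\end{lemma}

\begin{proof}
Let $Y'$ be a log resolution of $(Y/\F,\pi(E))$, and let $E'$ be the sum of the strict transform and the exceptional curves. The inequality follows from \eqref{canonical}. Blow up $Y$ over the images of the exceptional curves until we get a morphism $h\colon\hat Y\to Y'$. Then $(\hat Y,h^{-1}(E'))$ is admissible, with the same $e$ as $(Y,E)$.

The morphism $h$ has connected fibers, so a connected \'etale cover of a connected component of $E'$ stays connected after pullback. Thus each connected component of $E'$ is simply connected and consists of rational curves, and $(Y',E')$ is admissible. The number $t$ is unchanged. So is $\bar c_2$, because $h$ is a universal homeomorphism over $Y'\setminus E'$. We conclude by \eqref{logchern}.
\end{proof}

In characteristic $p$ an invariant curve may be singular at a regular point of the foliation. The singularity is then large.

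\begin{lemma}\label{cusp}
Let $\F$ be regular at $y$, and let $C$ be a reduced invariant curve which is singular at $y$. Then the delta invariant of $C$ at $y$ is at least $n=(p-1)/2$.
\end{lemma}

\begin{proof}
Choose a generator $\partial$ of $\F$ and formal coordinates $u,w_0$ with $\partial u=1$. Put $w=\sum_{j<p}(-u)^j\partial^j(w_0)/j!$. Then $u,w$ are coordinates and $\partial w\in(u^{p-1})$.

Let $f=\sum u^jf_j(w)$ be an equation of $C$. From $\partial f\in(f)$ we get $f_j\in(f_0)$ for $j<p$. We have $f_0\in(w^2)$, and $f_0\ne0$ because $u=0$ is not invariant. So $f=\alpha w^2+\beta u^p$ with $u\nmid\alpha$. The function $z=\alpha w/u^n$ on $C$ is integral, as $z^2=-\alpha\beta u$. If $hz\in\hat\O_{C,y}$, then $h\alpha w\in(u^n,\alpha w^2)$, and so $h\in(u^n,w)$. Thus $z$ generates a module of length at least $n$ modulo $\hat\O_{C,y}$.
\end{proof}

\section{A foliation of bounded degree}\label{s3}

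We fix an integer $e\ge1$, and a minimal pair $(Y,E)$ with $e(Y,E)\le e$. By Ekedahl \cite{Ek88}, the system $|5K_S|$ embeds the canonical model of $S$. In particular the twisted forms $s'ds-s\,ds'$, with $s,s'\in H^0(5K_Y)$, generate $\Omega^1_Y(10K_Y)$ at the generic point.

\begin{proposition}\label{foliation}
Assume $p\ge13$ and $V\ge256e^2$. There is a foliation $\F$ on $Y$ such that $\bL$ is big and $x:=P\cdot\bKF\le2e$. If $x\ge0$, then also $t\le2e$.
\end{proposition}

\begin{proof}
We have $K_Y\cdot P\ge H\cdot P\ge\sqrt{TV}\ge16e$ and $K_Y\cdot N\ge0$. By \eqref{logchern},
$$\delta:=\bK^2-4\bar c_2\ge K_Y\cdot P-2t-4(e-t)\ge\tfrac34\sqrt{TV}\ge\tfrac34T .$$
Strongly semistable bundles satisfy Bogomolov's inequality \cite[Thm.~3.2]{La04}. So, fixing a polarization, there is a least $n\ge0$ such that the $n$-th Frobenius pullback of $\Omega_Y^1(\log E)$ is unstable. Let $\O_Y(D_n)$ be its maximal destabilizing subsheaf, and put $\xi=2D_n-p^n\bK$. Then $\xi$ has positive degree and $\xi^2\ge p^{2n}\delta$, so $\xi$ is big.

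Suppose $n>0$. By Cartier descent, the canonical connection does not preserve $\O_Y(D_n)$. Its second fundamental form is a nonzero map $\O_Y(\xi)\to\Omega^1_Y$. Wedging with a suitable $s'ds-s\,ds'$ gives a nonzero section of $11K_Y-\xi$. Hence
$$11T\ge H\cdot\xi\ge p\sqrt{T\delta}\ge\tfrac{\sqrt3}{2}\,pT,$$
which is false for $p\ge13$. So $n=0$, and $D_0=\bL$ for a foliation $\F$. Since $\xi=\bL-\bKF$ is big, $\bL$ is big and $x<V/2$.

We now split $\bL$ and $\bKF$ into their parts in the span of the components of $G$ and their parts orthogonal to it. We estimate the contribution to $\bL\cdot\bKF$ of each connected component of $G$. If $\Gamma\subset E$ meets $\beta$ other components of $E$, we have the residue sequence
\begin{equation}\label{residue}
0\to\O_{\P^1}(\beta-2)\to\Omega^1_Y(\log E)|_\Gamma\to\O_{\P^1}\to0 .
\end{equation}

Let $\Gamma_1,\dots,\Gamma_m$ be a twig, with free end $\Gamma_1$. By \eqref{residue}, the integers $\ell_i=-\bL\cdot\Gamma_i$ are nonnegative. Also $\bK\cdot\Gamma_1=-1$, and $\bK\cdot\Gamma_i=0$ for $i>1$. Let $(g_{ij})$ be the inverse of the matrix $(-\Gamma_i\cdot\Gamma_j)$. Its entries are positive, and $g_{ii}/g_{i1}\ge1$ is the determinant of the subchain $\Gamma_1,\dots,\Gamma_{i-1}$. The contribution of the twig is
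$$\sum_{i,j}g_{ij}\ell_i\ell_j-\sum_ig_{i1}\ell_i\ \ge\ \sum_i(g_{ii}-g_{i1})\ell_i\ \ge\ 0 .$$

Any other connected component $G_0$ of $G$ is a connected component of $E$. The part $N_0$ of $N$ on it satisfies $N_0^2=K_Y\cdot N_0+\bK\cdot G_0\ge-2$. Two vectors with sum $N_0$ in a negative definite space have product at least $N_0^2/4$. So $G_0$ contributes at least $-1/2$.

Let $D$ be the part of $\bKF$ orthogonal to $G$. By \eqref{c2} and \eqref{logchern}, $(P-D)\cdot D\le e-t/2$. Since $P\cdot D=x$ and $D^2\le x^2/V$, we get $x(1-x/V)\le e-t/2$. If $x\ge0$, this gives $x+t\le2e$.
\end{proof}

Let $A$ be a nonsingular projective variety with $\Omega^1_A$ nef. It contains no rational curves. So a rational map from a surface to $A$ is a morphism, and it contracts all rational curves.

\begin{proposition}\label{nonbig}
There is $V_1(e)\ge256e^2$ with the following property. Assume $p>12e+13$ and $V>V_1(e)$. Let $\F$ be as in Proposition \ref{foliation}, and let $a\colon Y\to A$ be a morphism with $da(\F)\ne0$. Then
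\begin{itemize}
\item[a)] $\bKF\sim M+R$, with $M$ nef and $R\ge E$ integral divisors,
\item[b)] $\bKF$ is not big, and $\F$ is $p$-closed,
\item[c)] $\vol(\bK+s\bKF)\le V+4es$ for all $s\ge0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $R$ be the divisor along which the nonzero map $a^*\Omega^1_A\to\O_Y(\bKF)$ vanishes, and let $M=\bKF-R$. Then $a^*\Omega^1_A\to\O_Y(M)$ is onto outside a finite set, so $M$ is nef. A component $\{f=0\}$ of $E$ is contracted by $a$. Along it, the image of $a^*\Omega_A^1$ in $\Omega^1_Y(\log E)$ is generated by forms $d(fu)=f(u\,df/f+du)$. So $R\ge E$, which proves a). In particular $0\le P\cdot E\le x\le2e$, and $t\le2e$.

To prove b), we will bound the degree of $\bKF$ on the minimal model $S$.

\emph{Step 1: $K_Y\cdot\bKF\le20e$.} Let $q$ be the number of twigs. The coefficient of $N$ at the curve where a twig meets $B$ is the reciprocal of the determinant of the twig, so it is at most $1/2$. Hence $2e\ge P\cdot B\ge-2t+q/2$, and $q\le12e$.

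By \eqref{residue}, $\bKF\cdot\Gamma\ge\min(0,\beta-2)$ for $\Gamma\subset E$. A component of $B$ has $\beta-2=\bK\cdot\Gamma\ge P\cdot\Gamma\ge0$. So each twig contributes at least $-1$ to $\Delta\cdot\bKF$, each other connected component of $G$ at least $-3$, and $B$ at least $0$. Therefore
$$K_Y\cdot\bKF=x-\Delta\cdot\bKF\le x+q+3t\le20e .$$

\emph{Step 2: $H\cdot\bKF\le K_Y\cdot\bKF$.} The divisor $K_Y-H$ is the sum of the total transforms $\E$ of the exceptional curves of the blowups in $\sigma$. Suppose that $\E\cdot\bKF<0$ for one of them. Let $\tau\colon Y\to Y^*$ contract the support of $\E$ to a nonsingular point $y$, and put $E^*=\tau_*E$. We may compute $\E\cdot\bKF$ on the blowup of $y$. By the first paragraph of \S\ref{s2}, it can be negative only if $\F$ is regular at $y$ and every component of $E^*$ through $y$ is invariant.

The curve $E^*$ is singular at $y$. Otherwise $(Y^*,E^*)$ would be admissible, with the same $V$ and no larger $e$, against minimality.

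Near $y$, the sheaf $\O(\tau_*\bKF)$ is generated by the image of a regular $1$-form. So $\bKF-\tau^*\tau_*\bKF$ is effective, and the nef divisor $P^*=\tau_*P$ satisfies $P^*\cdot\tau_*\bKF\le x$. By a), each component $C$ of $E^*$ has $P^*\cdot C\le2e$. Since $C$ is contracted by the nonconstant morphism $Y^*\to A$, we have $C^2\le0$. Hence
\begin{equation}\label{genus}
2p_a(C)-2+\sum_{C'\ne C}c_{C'}\,C\cdot C'\le P^*\cdot C\le2e ,
\end{equation}
where $C'$ runs over the other components of $E^*$.

If some $C$ is singular at $y$, then Lemma \ref{cusp} and \eqref{genus} give $p-1\le2e+2$. If not, two components $C,C'$ are nonsingular at $y$, and by Lemma \ref{cusp} they have contact of order at least $(p-1)/2$. As $E$ has normal crossings, $C'$ is blown up at least three times by $\tau$. So $c_{C'}\ge1/3$ by \eqref{third}, and \eqref{genus} gives $(p-1)/6\le2e+2$. Both cases contradict $p>12e+13$.

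\emph{Step 3.} We now have $H\cdot E\le H\cdot\bKF\le20e$. By \eqref{hodge}, $V\le(T+20e)^2/T$, so $T$ is large when $V$ is. If $V_1(e)$ is large enough, Lemma A of the appendix shows that $\sigma_*M+\sigma_*R$ is not big. Hence $\bKF$ is not big. As $\bL$ is big, $p\bKF-\bL$ has no sections, and so $\F$ is $p$-closed. This proves b).

For c), let $P+\Xi$ be the positive part of $\bK+s\bKF$. Then $N+s\bKF-\Xi$ is effective, so $P\cdot\Xi\le2es$. Since $N\le R$, the class $(s+1)\bKF-\Xi$ is pseudoeffective, and so $\Xi$ is not big. If $P\cdot\Xi>0$, this forces $\Xi^2\le0$, and $(P+\Xi)^2\le V+4es$. If $P\cdot\Xi\le0$, then $(P+\Xi)^2\le V$ by \eqref{hodge}.
\end{proof}

\section{The inequality up to Frobenius}\label{s4}

We first bound the volume, independently of $p$.

\begin{proposition}\label{bounded}
Let $e\ge1$ and $p>12e+13$. Let $X$ be a surface with $c_2(X)\le e$ and with a nonconstant morphism to a nonsingular projective variety with nef cotangent bundle. Assume that all inseparable quotients of $X$ are of general type. Then there is a minimal pair $(Y,E)$, with $Y$ an inseparable quotient of $X$, such that $e(Y,E)\le c_2(X)$ and $V(Y,E)\le V_1(e)+1$.
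\end{proposition}

\begin{proof}
Let $\mathcal P$ be the class of admissible pairs $(Y,E)$ with $Y$ an inseparable quotient of $X$ and $e(Y,E)\le c_2(X)$. It contains $(X,0)$. It is stable under the operations of Proposition \ref{minimal} and Lemma \ref{quotient}, and under the Frobenius twist $Y\mapsto Y^{(p)}$. Let $V_*$ be the infimum of $V$ on $\mathcal P$. We assume $V_*>V_1(e)$, and seek a contradiction.

Take a minimal pair in $\mathcal P$ with $V<2V_*$. Its surface $Y$ dominates a Frobenius twist of $X$, so there is a nonconstant morphism $a\colon Y\to A$ with $\Omega^1_A$ nef. If $a(Y)$ is a curve, we replace $A$ by the curve in the Stein factorization, which has positive genus. We now modify the pair, keeping it minimal, keeping a morphism to $A$ through which $a$ factors, and keeping
\begin{equation}\label{keep}
V\le2V_*+p .
\end{equation}

Let $\F$ be the foliation of Proposition \ref{foliation}. If $da(\F)\ne0$, we stop. If $da=0$, then $a$ factors through $Y\to Y^{(p)}$, and we pass to the twisted pair. In the remaining case $\F=\ker da$. It is $p$-closed, and $a$ factors through $Y/\F$. Lemma \ref{quotient}, Proposition \ref{minimal} and \eqref{hodge} give a minimal pair of volume at most
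$$\frac{(V+2ep)^2}{pV}=\frac Vp+4e+\frac{4e^2p}{V}\le\frac{2V_*}{p}+1+4e+\frac p{64},$$
so \eqref{keep} is preserved.

This process stops. If $a(Y)$ is a surface, each step lowers the degree of $Y\to a(Y)$. Suppose that $A$ is a curve. Then $k(A)$ is algebraically closed in $k(Y)$, so $da\ne0$ at every step, and after $i$ steps the function field is $k(A)\cdot k(Y)^{p^i}$. For large $i$ this is the function field of a smooth curve over $k(A)$. At that stage a general fiber of $a$ is nonsingular and disjoint from $E$. If $\F=\ker da$, then $\bL$ has degree zero on this fiber, which is impossible because $\bL$ is big.

So we reach a pair satisfying \eqref{keep} with $da(\F)\ne0$. By Proposition \ref{nonbig} and Lemma \ref{quotient}, there is a pair in $\mathcal P$ of volume at most
$$V/p+4e\le2V_*/p+1+4e<V_*,$$
a contradiction.
\end{proof}

Pairs of bounded volume can be compared with characteristic zero.

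\begin{proposition}\label{lifting}
For every $v$ there is $p_1(v)$ with the following property. If $p>p_1(v)$ and $(Y,E)$ is a minimal pair with $V\le v$, then the minimal model $S$ of $Y$ has a projective lifting to $W(k)$, and $K_S^2\le3e(Y,E)$.
\end{proposition}

\begin{proof}
Let $S_c$ be the canonical model, and let $E_c$ be the pushforward of $E$ to it. By \eqref{degE}, in the embedding by $|5K_S|$ they are reduced subschemes of degrees at most $25v$ and $15v$, in a projective space of bounded dimension. So the pairs $(S_c,E_c)$ are geometric fibers of one family over a base of finite type over $\Z$ \cite[Cor.~6.11]{Kl71}.

Over a geometric generic point of the base in characteristic zero, take the minimal resolution and then a log resolution. Spread them out over an \'etale cover of an open subset which is smooth over $\Z$. We continue by Noetherian induction. We discard the strata with no normal fibers, and we exclude the finitely many primes over which a whole stratum lies. A $k$-point of a smooth $\Z$-scheme lifts to $W(k)$. So for large $p$ we obtain a birational morphism $S^+\to S$, and a simple normal crossings divisor $E^+$ on $S^+$ containing the preimage of $E_c$ and all curves exceptional over $S_c$, such that these data lift projectively to $W(k)$.

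Blow up points of $S^+$ until we get a surface $\hat Y$ dominating $Y$, adding the exceptional curves to $E^+$. Each blowup lifts, by choosing a section inside the smallest stratum through the point. Let $\hat E$ be the strict transform of $E$ plus the exceptional curves of $\hat Y\to Y$. It is part of the lifted divisor. So we get an admissible pair in characteristic zero, whose $e$ is $e(Y,E)$, on a surface whose minimal model is of general type with $c_1^2=K_S^2$.

Apply Proposition \ref{minimal} to this pair. We obtain a dlt pair $(Z,B_Z)$, which we may take over $\C$, with $K_Z+B_Z$ nef. By \eqref{degE} and \eqref{logchern},
$$K_S^2\le(K_Z+B_Z)^2,\qquad e_{\rm top}(Z\setminus B_Z)\le e(Y,E).$$
The logarithmic BMY inequality \cite{Mi84,La03} says that $(K_Z+B_Z)^2$ is at most three times the orbifold Euler number of $Z\setminus B_Z$, and the latter is at most $e_{\rm top}(Z\setminus B_Z)$.
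\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $e\ge1$. An irregular surface has a nonconstant morphism to its Albanese variety, whose cotangent bundle is trivial. Take $p_0(e)=\max\{12e+13,\ p_1(V_1(e)+1)\}$, and apply Propositions \ref{bounded} and \ref{lifting}. The required quotient is the minimal model $S$.
\end{proof}

\begin{remark}\label{limits}
Theorem \ref{main} also covers some simply connected surfaces, since there are complete intersections with ample cotangent bundle in every characteristic \cite{Xi18}. For an arbitrary surface, Proposition \ref{foliation} still applies. What we cannot exclude is that $\bKF$ is big, has no sections, and has very small volume. Even over $\C$, a lower bound for volumes of foliations of general type is an open question of Hacon and Langer \cite{HL21}.
\end{remark}

\section{A gap of order $p$}\label{s5}

\subsection{Closed forms with many zeros}\label{s51}

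The next proposition will show that, when $c_1^2$ is small compared with $p$, our foliation is not tangent to the fibers of the Albanese map.

\begin{proposition}\label{closed}
There is an absolute constant $c$ with the following property. If a minimal surface of general type $X$ has a nonzero closed regular $1$-form $\eta$ whose divisor of zeros $D$ is big, then $p\le c\,K_X^2$.
\end{proposition}

\begin{proof}
Write $K=K_X$ and $T=K^2$. Let $\rho\colon\hat X\to X$ be the minimal log resolution of $D_{\rm red}$, with reduced total transform $\sum D_i$. As a logarithmic form, $\rho^*\eta$ vanishes to some order $m_i\ge1$ along $D_i$. The divisor $\Theta=\sum m_iD_i$ is big, so $\Theta\cdot D_i>0$ for some $i$, which we fix.

The residue of $\rho^*\eta$ along $D_i$ is a section of $\O(-\Theta)|_{D_i}$, so it is zero. Thus at a general point of $D_i=\{u=0\}$ we have
$$\rho^*\eta=u^{m_i}(\alpha\,du/u+\beta\,dw),\qquad u\mid\alpha,\quad u\nmid\beta .$$
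Closedness says $\partial_w\alpha=m_i\beta+u\,\partial_u\beta$, and so $p\mid m_i$. It remains to prove $m_i=O(T)$.

Wedging $\eta$ with a suitable $s'ds-s\,ds'$ gives a divisor $\Lambda\in|11K|$ with $\Lambda\ge D$. Let $\nu$ be the order of vanishing along $D_i$. Every center of $\rho$ lies on the strict transform of $D$, so
$$m_i\le\nu(\Lambda)+\nu(K_{\hat X/X})+1\le2\nu(\Lambda)+1 .$$

We first bound the multiplicities $n_C$ of the components $C$ of $\Lambda$. We have $\sum n_C\,K\cdot C=11T$, which takes care of the curves with $K\cdot C>0$. For such a curve, let $C^*=C+\lambda$ be orthogonal to all $(-2)$-curves, with $\lambda$ supported on them. Then
$$-\lambda^2=C^{*2}-C^2\le(K\cdot C)^2/T+K\cdot C+2\le14\,K\cdot C .$$
The inverse $(g_{jl})$ of an ADE Cartan matrix satisfies $0<g_{jl}\le3g_{jj}$, so the coefficients of $\lambda$ are at most $-3\lambda^2$. Since $\Lambda=\sum n_CC^*$, with the sum over the curves with $K\cdot C>0$, the multiplicities of the $(-2)$-curves are $O(T)$ as well. We are done if $D_i$ is not exceptional.

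Otherwise let $y_1,\dots,y_r$ be the chain of infinitely near points whose last blowup produces $D_i$. Let $C$ be a component of $D$ passing through $y_r$, and put $\mu_j=\mult_{y_j}C$. By the proximity inequalities, $\nu(C')\le\sum\mu_j\mult_{y_j}C'$ for every curve $C'$. So Noether's formula for intersection multiplicities gives
$$\nu(\Lambda-n_CC)\le(\Lambda-n_CC)\cdot C\le11\,K\cdot C+n_C(K\cdot C+2)=O(T).$$
If a second component of $D$ passes through $y_r$, the same estimate for it bounds $\nu(n_CC)$.

If not, then $C$ together with the exceptional curves fails to have simple normal crossings at each $y_j$. The points with $\mu_j\ge2$ contribute at most $4p_a(C)$ to $\sum\mu_j^2$. Once $C$ has become nonsingular, it has contact at most $\mu_1$ with each exceptional curve, so at most $\mu_1\le2p_a(C)$ points remain. Hence $\nu(C)\le6p_a(C)$. Since $C^2\le11\,K\cdot C$, we get $\nu(n_CC)=O(T)$.
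\end{proof}

\subsection{Quotients of bounded volume}\label{s52}

Call a singular point of a foliation \emph{nilpotent} if the linear part of a local generator is nilpotent, possibly zero. Near a singular point which is not nilpotent, a $p$-closed foliation is formally generated by $u\partial_u+\lambda w\partial_w$ with $\lambda\in\mathbb F_p^*$ \cite{RS76}. The quotient is then toric, and so klt. At a regular point the quotient is nonsingular.

\begin{lemma}\label{seidenberg}
For every $\mu$ there is $n(\mu)$ with the following property. If $p>n(\mu)$, a foliation whose singular scheme has length at most $\mu$ has no nilpotent singular points after at most $n(\mu)$ blowups.
\end{lemma}

\begin{proof}
It is enough to treat one singular point. Suppose that we have formal forms $f_i\,du+g_i\,dw$ in characteristics $p_i\to\infty$, with $(u,w)^\mu\subset(f_i,g_i)$, which need more and more blowups. Taking the ultraproduct of each coefficient, we get a formal form over an algebraically closed field of characteristic zero. Its zero is isolated, because the inclusion depends only on a finite jet.

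By Seidenberg's theorem \cite{Se68}, a sequence of $n$ blowups removes its nilpotent points. Let $m$ exceed by two its orders of vanishing along the exceptional curves. Terms of order at least $m$ change the saturated form only by a multiple of the square of the ideal of the exceptional locus. So the same blowups work for every form with the same $m$-jet. The existence of such blowups is a first order condition on this jet, and hence holds for infinitely many $i$. This is a contradiction.
\end{proof}

We will use the following case of \cite[Thm.~2]{HK19}: the volumes $\vol(K_Z)$ of projective klt surfaces $Z$, over all algebraically closed fields, satisfy the descending chain condition.

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume $e\ge1$. Suppose that there is a sequence of counterexamples $X$ with $T/p\to0$, where $T=K_X^2$. Then $p\to\infty$, and so $T\to\infty$ by Proposition \ref{lifting}. We pass to subsequences freely.

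Let $\F$ be the foliation of Proposition \ref{foliation} for the pair $(X,0)$. Let $a$ be the identity if $\Omega_X^1$ is nef, and the Albanese map otherwise. We claim that $da(\F)\ne0$. In the second case, a nonzero form on the Albanese variety pulls back to a nonzero closed form \cite{Ig55}. If this form vanished on $\F$, its divisor of zeros would be linearly equivalent to the big divisor $\bL$, against Proposition \ref{closed}.

So Proposition \ref{nonbig} applies. The foliation is $p$-closed, and $K_\F\sim M+R$ is not big, whence $K_\F^2\le0$. By \eqref{c2}, $\length\Sigma=c_2(X)-x+K_\F^2$, with $0\le x\le2e$. Therefore
$$\length\Sigma\le e,\qquad K_\F^2\ge-e .$$

The number of $(-2)$-curves $\Gamma$ on $X$ is bounded. Indeed, if $K_\F\cdot\Gamma=0$, then $\Gamma$ is invariant and meets $\Sigma$, so there are at most $2e$ such curves. Among the others we can choose at least half, say $m$, which are pairwise disjoint. The projection of $K_\F$ orthogonal to them has square at least $m/2-e$, and at most $x^2/T$. This bounds $m$.

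Thus $R$ has boundedly many components. They and $K_\F$ have bounded degree against $K_X$, and their squares are bounded below. By the Hodge index theorem, all their intersection numbers and arithmetic genera are bounded.

By Lemma \ref{seidenberg}, after a bounded number of blowups $\hat X\to X$ the foliation has no nilpotent points. Let $D$ be its canonical class on $\hat X$. By \eqref{c2}, each blowup changes $\length\Sigma$ by $1+l-l^2$, so the integers $l$ of \S\ref{s2} are bounded. Let $\mathcal C$ consist of the exceptional curves and the strict transforms of the components of $R$. We may now assume that the number of blowups, and all intersection numbers among $K_{\hat X}$, $D$ and the curves of $\mathcal C$, except for $K_{\hat X}^2$, are constant along the sequence.

The divisor $D$ is not big, since its pushforward is not. Both $K_{\hat X}$ and $D$ are sums of a nef divisor and an effective divisor supported on $\mathcal C$; for $D$ we use the map $a^*\Omega_A^1\to\O(D)$ as before. So for $s\ge0$ the negative part of $K_{\hat X}+sD$ is supported on $\mathcal C$. It is the least effective combination of curves of $\mathcal C$ whose subtraction leaves nonnegative degree on all of them. Hence it is the same piecewise linear function of $s$, with finitely many pieces, for all members of the sequence.

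It follows that $\vol(K_{\hat X}+sD)-T$ is a fixed polynomial in $s$ for $s$ beyond a fixed bound. As $\vol(D)=0$, this polynomial has the form $\alpha s+\beta$. The surface $Z=\hat X/\F$ is klt, and by \eqref{canonical}
$$\vol(K_Z)=\frac{T+\alpha(p-1)+\beta}{p}=\alpha+\frac{T+\beta-\alpha}{p}.$$
Since $T\to\infty$ and $T/p\to0$, these volumes converge to $\alpha$ strictly from above. This contradicts the descending chain condition.
\end{proof}

\section*{Appendix. Divisors of bounded degree}

Here $k$ is algebraically closed of any characteristic. The difficulty in the following lemma is that we have no bound on the number of $(-2)$-curves.

\begin{lemmaA}
For every $b$ there is $T_0(b)$ with the following property. Let $S$ be a minimal surface of general type with $K_S^2>T_0(b)$. Let $M$ be a nef divisor and $R$ an effective divisor, both integral, with $K_S\cdot(M+R)\le b$. Then $M+R$ is not big.
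\end{lemmaA}

\begin{proof}
Let $C_0=M$, and let $C_1,\dots,C_n$ be the components of $R$ of positive canonical degree, so that $n\le b$. Let $C_i^*=C_i+\lambda_i$ be the pullback of the image of $C_i$ in the canonical model. Let $\theta$ be the largest eigenvalue of $Q=(C_i^*\cdot C_j^*)$.

Suppose that $M+R$ is big. Then so is its image in the canonical model, whose positive part is a combination of the images of the $C_i$. So $\theta>0$. By the Hodge index theorem, $\theta\le b^2/K_S^2$. It is therefore enough to show that, for fixed $b$, these positive numbers $\theta$ cannot tend to zero. We may assume $\theta\le1$.

We have $-b-2\le C_i^2\le C_i^{*2}=C_i^2-\lambda_i^2\le1$. So $-\lambda_i^2\le b+3$. The entries of $Q$ are bounded, because $I-Q$ is positive semidefinite with bounded diagonal. At each singular point $z$ of the canonical model, $\lambda_i$ gives a weight $\lambda_{i,z}$ of the corresponding root system, and
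$$Q_{ij}=C_i\cdot C_j+\sum_z(\lambda_{i,z},\lambda_{j,z}),$$
where the pairing is positive definite. A nonzero weight has square at least $1/2$, so only boundedly many points contribute.

For a point of type $D$ or $E$, the products lie in $\frac1{12}\Z$. For a point of type $A_{m-1}$, the weight $\lambda_{i,z}$ is the projection of a vector $u_i\in\Z^m$ to the hyperplane of sum zero. We may choose $u_i$ with coordinate sum $s_i$ satisfying $|s_i|\le m/2$. Then
$$(\lambda_{i,z},\lambda_{j,z})=u_i\cdot u_j-s_is_j/m .$$
In particular $(\lambda_{i,z},\lambda_{i,z})\ge|s_i|/2$, so the $s_i$ are bounded. Thus
$$Q=Q_0-\sum_z\frac1{m_z}\,s_zs_z^{\mathsf T},$$
where the matrix $Q_0$ and the integer vectors $s_z$ range over a finite set.

Given a sequence of such matrices, pass to a subsequence along which $Q_0$ and the $s_z$ are constant and each $m_z$ is nondecreasing. Along it $\theta$ is nondecreasing, so it does not tend to zero.
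\end{proof}

\end{document}
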